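# Generic Simplicity of the Dirac Spectrum on Closed Hyperbolic Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every eigenvalue of the Dirac operator on a closed spin surface has even multiplicity. We prove that on almost every closed hyperbolic surface of genus at least three, the nonzero spectrum has no further degeneracy. For every spin structure, each nonzero eigenvalue has multiplicity exactly two, and different spin structures have no nonzero eigenvalue in common. The proof pinches a pair of curves along which the spin structures bound. A persistent multiplicity then forces a polynomial relation between Fourier coefficients of the resolvent on a surface with cusps, and we show that there is no such relation.

*Mathematics Subject Classification:* 58J50; 53C27; 30F60

## 1 Introduction

### Generic multiplicities

The eigenvalues of a geometric operator are expected to be, generically, as simple as its symmetries allow. Results in this direction include:

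1. Uhlenbeck's theorem [Uh] that the Laplacian of a generic Riemannian metric has simple spectrum;
2. Dahl's analogue [Da] for Dirac operators on three-manifolds; and
3. the theorems of Maier [Ma] and Ammann, Dahl and Humbert [ADH] that a generic metric has no more harmonic spinors than the index theorem requires.

The proofs of (1) and (2) split an eigenvalue by using an infinite-dimensional supply of perturbations. Hyperbolic metrics on a surface of genus $g$ have only $6g-6$ parameters, and a multiple eigenvalue need not split to first order in any of them. This is the basic difficulty in the generic simplicity problem on Teichmüller space. In this paper we solve that problem for the Dirac operator when $g\ge3$.

### Hyperbolic spin surfaces

Let $\Sigma$ be a closed oriented surface of genus $g$, with Teichmüller space $\mathcal T$. Each $X\in\mathcal T$ and each of the $2^{2g}$ spin structures $\sigma$ give a Dirac operator $D_{X,\sigma}$. Its spectrum is symmetric around zero. It commutes with a quaternionic structure, so its eigenspaces have even complex dimension. This is known as Kramers degeneracy; see [BS].

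### Results

Our main result, Theorem 2.3, states that if $g\ge3$, then for almost every $X\in\mathcal T$,
$$
\sum_\sigma\dim_{\mathbb C}\ker(D_{X,\sigma}-\lambda)\in\{0,2\}\qquad\text{for all }\lambda\ne0. \tag{1.1}
$$
In particular, on such a surface a single nonzero Dirac eigenvalue determines the spin structure. To our knowledge, it was not known before that any closed hyperbolic spin surface has only double nonzero eigenvalues.

The proof has three ingredients:

1. eigenvalue branches stay bounded when two suitable curves are pinched;
2. no positive number is an eigenvalue for all hyperbolic metrics on a component of the limit surface;
3. outside a countable set of spectral parameters, the Fourier coefficients of the resolvent in a cusp of such a component are algebraically independent functions of the metric, apart from the relations imposed by the quaternionic structure.

The argument does not cover genus two; see Remark 3.6. We discuss earlier work in Section 2.5.

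## 2 Preliminaries and result

We write $e(x)=e^{2\pi ix}$. Dimensions of spaces of spinors are complex.

### 2.1 Spin surfaces

Spin structures on $\Sigma$ correspond to quadratic refinements $q$ of the intersection form on $H_1(\Sigma;\mathbb Z/2)$ [Jo]. A simple closed curve has $q=0$ exactly when the induced spin structure on it bounds. We then call the curve *antiperiodic*, and otherwise *periodic*. The same terms are used for cusps.

The quaternionic structure is an antiunitary map $J$ with $J^2=-1$, which commutes with $D$ and interchanges the half-spinor bundles. So $\dim\ker D=2h$, where $h=\dim\ker D^+$. The parity of $h$ is independent of the metric [At].

The *reduced spectrum* of $D$ is the multiset in $[0,\infty)$ in which $\lambda>0$ has multiplicity $\frac12\dim\ker(D-\lambda)$, and $0$ has multiplicity $\lfloor h/2\rfloor$. Each entry accounts for four eigenvalues of $D^2$.

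Locally on a Teichmüller space, we choose the hyperbolic metrics to depend real-analytically on the parameters, and to be fixed far out in any cusps. We identify their spinor bundles as in [BG]. The ordered entries of the reduced spectrum are locally Lipschitz functions on $\mathcal T$.

Suppose that $\lambda(t)$ is an eigenvalue for a smooth family of metrics $\mathsf g_t$, and is differentiable at $t$. By first-order perturbation theory and [BG], there is a unit eigenspinor $\psi$ such that
$$
\dot\lambda=-\frac12\int\langle\dot{\mathsf g},\Theta\rangle,\qquad
\Theta(V,W)=\frac12\operatorname{Re}\langle V\cdot\nabla_W\psi+W\cdot\nabla_V\psi,\psi\rangle. \tag{2.1}
$$
Here $\operatorname{tr}\Theta=\lambda|\psi|^2$. On a closed hyperbolic surface, the Lichnerowicz formula gives $\int|\Theta|\le C(1+|\lambda|)$.

### 2.2 Dirac operators on necks

Collars and cusps have metrics $dr^2+\rho(r)^2dx^2$, with $x\in\mathbb R/\mathbb Z$.

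- On the collar of a geodesic of length $\ell$, we have $\rho=\ell\cosh r$, and we put $w=\ell\sinh r$.
- On a cusp, we have $\rho=e^{-r}$, and we put $w=\rho$.

For a small fixed $w_0>0$, the region $|w|\le w_0$ is called a *neck*. Its area is at most $2w_0$.

We use the standard normal form of the Dirac operator on such a region; see [Bä1] or [HW, Section 3.3]. If a spinor is written as $\rho^{-1/2}(u,v)$, then
$$
D(u,v)=\big(-\partial_rv-i\rho^{-1}\partial_xv,\ \partial_ru-i\rho^{-1}\partial_xu\big),\qquad J(u,v)=(\bar v,-\bar u).
$$
Expand $(u,v)=\sum_m(u_m,v_m)e(mx)$, where $m\in\mathbb Z+\frac12$ in the antiperiodic case and $m\in\mathbb Z$ in the periodic case. Put
$$
(a_m,b_m)=\begin{cases}(u_m,v_m)&m>0,\\ (v_m,-u_m)&m<0,\\ (u_0-iv_0,\,u_0+iv_0)&m=0.\end{cases}
$$
Let $m\neq0$ and $\nu=2\pi|m|\ge\pi$. In the coordinate $y$ with $dy=dr/\rho$, the eigenvalue equation for the $m$th mode is
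$$
a_y=-\nu a+\lambda\rho b,\qquad b_y=\nu b-\lambda\rho a. \tag{2.2}
$$
On these modes, $J$ acts by $(Ja)_m=\operatorname{sgn}(m)\,\overline{a_{-m}}$, and in the same way on $b$.

Let $y$ run over $[0,L]$ on the neck. Then $L=\infty$ for a cusp, and $L\sim\pi/\ell$ for a collar as $\ell\to0$. Given a compact set of values of $\lambda\in\mathbb C$, we always take $w_0$ and $\ell$ so small that $|\lambda|\rho\le1$ on the neck.

**Lemma 2.1.** *Let $m\ne0$. There is a unique solution of (2.2) with $a(0)=1$ which satisfies $b(L)=0$ in a collar, or is square-integrable in a cusp. It satisfies $|b|\le|a|\le Ce^{-\nu y}$. The numbers*
$$
Z_m=b(0),\qquad\text{and, in a collar,}\qquad \beta_m=a(L)=e^{-\nu L}\tilde\beta_m,
$$
*are holomorphic in $\lambda$, real for real $\lambda$, and satisfy $|Z_m|\le1/\nu$ and $C^{-1}\le|\tilde\beta_m|\le C$. Here $C$ is independent of $m$ and $\ell$. As $\ell\to0$, $Z_m$ converges to its value for a cusp, uniformly in $m$ and $\lambda$.*

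*Proof.* The Riccati equation for $z=b/a$, with the condition at $L$, is
$$
z(y)=\int_y^Le^{-2\nu(y'-y)}\lambda\rho(y')\big(1+z(y')^2\big)\,dy'.
$$
The right-hand side defines a contraction of $\{\sup|z|\le1\}$, and the fixed point satisfies $|z|\le1/\nu$. Young's inequality gives $\|z\|_{L^2(dy)}\le|\lambda|\,\|\rho\|_{L^2(dy)}/\nu$, and $\|\rho\|^2_{L^2(dy)}$ is the area of the neck. Hence
$$
a(y)=\exp\Big(-\nu y+\lambda\int_0^y\rho z\,dy'\Big)=e^{-\nu y+O(1)}.
$$
In a cusp, any independent solution grows exponentially in $y$, because Wronskians are constant.

The map above is also a contraction for the norm $\sup e^{-y}|z(y)|$. As $\ell\to0$, the function $\rho$ converges locally uniformly in $y$. So each $Z_m$ converges, and the bound $|Z_m|\le1/\nu$ makes the convergence uniform in $m$. ∎

At each of the two ends of a collar, we use coordinates in which $r$ increases into the neck. The two angular coordinates satisfy $x_1+x_2=\theta$, where $\theta$ is the twist. The two frames differ by a rotation through $\pi$. So the data $(a_{-m},b_{-m})$ at the second end equal $e(mθ)\,(b_m(L),a_m(L))$, up to a constant of modulus one.

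Equation (2.2) keeps its form when $a$ and $b$ are interchanged and $y$ is replaced by $L-y$. Therefore, boundary data extend to a solution on the neck if and only if
$$
b^{(1)}_m=Z_ma_m^{(1)}+\omega_m\,e(-m\theta)\,\beta_m\,a^{(2)}_{-m} \tag{2.3}
$$
for all $m$, and similarly with the ends interchanged. The constants $\omega_m$ have modulus one and do not depend on $\ell$, $\theta$ or $\lambda$. Solving the equation for $m=0$ shows that (2.3) also holds then, with $Z_0=0$ and $\beta_0=e^{i\lambda d}$, where $d$ is the Riemannian length of the neck.

For an antiperiodic cusp, the corresponding condition is $b_m=Z_ma_m$.

### 2.3 Matching operators

Let $K$ be the compact surface that remains after removing necks from a hyperbolic spin surface whose cusps, if any, are antiperiodic. Let $\mathcal H$ be the space of sequences indexed by boundary circles and modes, with squared norm $\sum(1+|m|)|a_m|^2$. For a compact operator $Q$ on $\mathcal H$, define
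$$
A(\lambda,Q)\colon H^1(K)\to L^2(K)\oplus\mathcal H,\qquad \psi\mapsto\big((D-\lambda)\psi,\ b(\psi)-Qa(\psi)\big).
$$
The conditions $b_m=0$ for $m\ne0$ and $v_0=0$ form a self-adjoint elliptic boundary condition of Atiyah–Patodi–Singer type; see [BB]. The operator $A(\lambda,Q)$ is a compact perturbation of this boundary value problem, so it is Fredholm of index zero.

If $Q$ is given by (2.3) on collars and by $Z=\operatorname{diag}(Z_m)$ on cusps, then $\ker A(\lambda,Q)$ is the $L^2$-eigenspace of the whole surface. The spectrum of that surface is discrete [Bä1].

Green's formula on $K$ reads
$$
\langle D\psi,\varphi\rangle-\langle\psi,D\varphi\rangle=\sum\Big(a_m(\psi)\overline{b_m(\varphi)}-b_m(\psi)\overline{a_m(\varphi)}\Big), \tag{2.4}
$$
where $(a_0,b_0)$ is to be replaced by $(u_0,v_0)$ in the terms with $m=0$. Adjoints and symmetry of operators on sequences always refer to the unweighted $\ell^2$ pairing.

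Now let the lengths of the collar geodesics tend to zero, keeping their twists $\theta$ and the other Fenchel–Nielsen coordinates fixed. The metrics on $K$ can be chosen to depend smoothly on these lengths up to and including zero. If the collars are antiperiodic, then by Lemma 2.1 the operators $A(\lambda,Q)$ converge in norm to the operator $A(\lambda,Z)$ of the cusped limit surface.

**Lemma 2.2.** *Suppose that the pinched collars are antiperiodic. Any family of $k$ orthonormal eigenspinors with eigenvalues tending to $\lambda_0$ has a subsequence converging in $H^1(K)$ to the restrictions of $k$ orthonormal $\lambda_0$-eigenspinors of the limit surface. The same holds if the collars are attached at one end only, with the condition $b(L)=0$ at the other end.*

*Proof.* Norm convergence and the Fredholm property imply that the restrictions are bounded in $H^1(K)$, and that their distance to the finite-dimensional space $\ker A(\lambda_0,Z)$ tends to zero. By Lemma 2.1, the mass in $\{y_0\le y\le L-y_0\}$ tends to zero as $y_0\to\infty$, uniformly in $\ell$. So inner products pass to the limit. ∎

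For a surface $Y$ with antiperiodic cusps, and $\lambda$ outside its spectrum, define the *response operator*
$$
G(\lambda,Y)f=a\big(A(\lambda,Z)^{-1}(0,f)\big),\qquad f\in\mathcal H. \tag{2.5}
$$
For real $\lambda$, it is symmetric by (2.4), and it commutes with $J$. This remains true if $Z$ is replaced by a symmetric operator $Q$ commuting with $J$ for which $A(\lambda,Q)$ is invertible. At a given cusp, these two symmetries say that
$$
\overline{G_{mn}}=G_{nm},\qquad G_{mn}=\operatorname{sgn}(mn)\,G_{-n,-m}. \tag{2.6}
$$
In particular $G_{m,-m}=0$. For any $M$, the entries with $m+n>0$ are linear coordinates on the complexification of the real vector space of matrices $(G_{mn})_{|m|,|n|\le M}$ satisfying (2.6).

### 2.4 A generic simplicity theorem

**Theorem 2.3** (generic simplicity of the Dirac spectrum). *Let $g\ge3$. There is a meagre subset of $\mathcal T$ of Lebesgue measure zero such that, for every $X$ outside it,*

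*(a) for every spin structure $\sigma$, every nonzero eigenvalue of $D_{X,\sigma}$ has multiplicity exactly two;*

*(b) for $\sigma\ne\sigma'$, the operators $D_{X,\sigma}$ and $D_{X,\sigma'}$ have no common nonzero eigenvalue.*

**Remark 2.4.** A spin structure on $X$ amounts to a lift $\Gamma\subset\mathrm{SL}_2(\mathbb R)$ of its Fuchsian group. Part (a) says that, for generic $\Gamma$, every irreducible odd principal series representation occurring in $L^2(\Gamma\backslash\mathrm{SL}_2(\mathbb R))$ has multiplicity exactly two.

### 2.5 Relations to other results

Bolte and Stiepan [BS] analyse the symmetries that force multiplicities of Dirac eigenvalues on hyperbolic surfaces. Theorem 2.3(a) gives the matching generic upper bound for spin Dirac operators. The dependence of the spectrum on the spin structure is surveyed in [Bä2].

The eigenvalue zero is a matter of complex geometry [At, Hi]. We use the fact that each spin structure on a closed surface has $h\le1$ for some conformal structure [Ma, ADH].

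Dirac spectra of degenerating surfaces were studied by Bär [Bä1], Pfäffle [Pf], Stan [St] and Anghel [An]. Lemma 2.2 is a simple form of the known spectral convergence. Convergence of ordered eigenvalues is not enough here, because a multiple branch could cross infinitely many other branches during a degeneration. For the Laplacian, limits of branches were obtained by Wolpert [Wo] and Judge [Ju]. Proposition 3.1 is a counterpart for Dirac operators. The logarithmic estimate behind it is of the kind found by Colin de Verdière and Parisse [CP].

Hillairet and Judge [HJ] used degeneration to prove generic simplicity in another finite-dimensional family, that of Euclidean triangles. There the model operators have separated variables. Our limit surfaces have eigenvalues of unknown multiplicity, and we make no assumption about them.

The Fourier expansion in Section 3.6 is classical for automorphic forms [Fa]. Treating multiplicatively independent terms of a Dirichlet series as independent variables is an idea that goes back to Bohr and Ostrowski [Os].

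## 3 Proof of Theorem 2.3

We first state three propositions and deduce the theorem from them. They are proved in Sections 3.4–3.6.

### 3.1 A degeneration

Fix spin structures $\sigma\ne\sigma'$ and put $\mathcal D=D_\sigma\oplus D_{\sigma'}$. Its reduced spectrum is the union, with multiplicities, of those of the summands. It suffices to show that this multiset generically has no repeated entry. The constructions of Section 2 are applied to $\mathcal D$ by taking direct sums.

We choose a decomposition $\Sigma=\Sigma_1\cup\Sigma_2$ along two curves $\gamma_1,\gamma_2$ such that:

- $\Sigma_1$ and $\Sigma_2$ are connected, of genus $1$ and $g-2\ge1$, with two boundary circles each;
- $\gamma_1$ and $\gamma_2$ are antiperiodic for both spin structures;
- each $\Sigma_i$ contains a nonseparating curve $\eta_i$ on which $\sigma$ and $\sigma'$ differ.

To see that this is possible, write $q-q'$ as intersection with a class $d\ne0$. The space $d^\perp$ has a four-dimensional subspace not containing $d$. By Chevalley's theorem, this contains a class $c\ne0$ with $q(c)=0$. Then also $q'(c)=0$.

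Take any decomposition of the required topological type. Choose curves $\eta_i,\eta_i^*\subset\Sigma_i$ meeting once, and put $c_0=[\gamma_1]=[\gamma_2]$ and $d_0=[\eta_1^*]+[\eta_2^*]$. By Witt's theorem, a symplectic automorphism maps $(c_0,d_0)$ to $(c,d)$. It is induced by a diffeomorphism, and the image of the decomposition has the required properties.

Let $\mathcal P_i$ be the Teichmüller space of complete finite-area hyperbolic metrics on the interior of $\Sigma_i$, with two additional real parameters specifying the origin of $x$ in each cusp. It is a connected real-analytic manifold. The cusp corresponding to $\gamma_1$ is called the *first cusp*.

For $Y_i\in\mathcal P_i$, define $X(\ell,Y_1,Y_2)\in\mathcal T$ in Fenchel–Nielsen coordinates as follows. Open the cusps to geodesics $\gamma_1,\gamma_2$ of lengths
$$
\ell_1=\ell,\qquad\ell_2=\ell^2,
$$
and glue so that the origins match.

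**Proposition 3.1.** *Let $\lambda(\ell)\ge0$ be a locally Lipschitz function such that $\lambda(\ell)$ is an eigenvalue of $\mathcal D$ on $X(\ell,Y_1,Y_2)$. Then $\lambda(\ell)$ is bounded as $\ell\to0$.*

**Proposition 3.2.** *For every $\lambda>0$, the set of $Y\in\mathcal P_i$ with $\lambda\in\operatorname{spec}\mathcal D_Y$ is a proper analytic subset.*

Let $G^\varsigma_{mn}(\lambda,Y)$, for $\varsigma\in\{\sigma,\sigma'\}$, be the entries of the response operators at the first cusp.

**Proposition 3.3.** *There is a countable set $E_i\subset\mathbb R$, independent of $w_0$, with the following property. For $\lambda>0$ outside $E_i$, the functions*
$$
Y\mapsto G^\varsigma_{mn}(\lambda,Y),\qquad m+n>0,\quad\varsigma\in\{\sigma,\sigma'\},
$$
*are algebraically independent over $\mathbb C$ on every nonempty open subset of $\mathcal P_i$ on which they are defined.*

### 3.2 Persistent multiplicities

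**Lemma 3.4.** *Suppose that the set of $X\in\mathcal T$ whose reduced spectrum has a repeated entry is not both null and meagre. Then there is a locally Lipschitz function $\lambda_*\colon\mathcal T\to[0,\infty)$ such that $\lambda_*(X)$ is a repeated entry for every $X$.*

*Proof.* Let $\lambda$ be an entry at $X$. For nearby metrics, consider the entries $\lambda_1,\dots,\lambda_k$ close to $\lambda$. Their even power sums are analytic, being traces of powers of $\mathcal D^2$ on a spectral subspace, divided by four. So the local discriminant $\prod_{i<j}(\lambda_i^2-\lambda_j^2)^2$ is analytic.

Let $\mathcal Z$ be the set of pairs $(X,\lambda)$ for which this discriminant vanishes identically near $X$. If $\mathcal Z$ were empty, the set in the statement would be covered by countably many zero sets of nonzero analytic functions on balls. So $\mathcal Z\neq\emptyset$.

The set $\mathcal Z$ is closed by the identity theorem. Its projection to $\mathcal T$ is an open map. Indeed, at a nearby point, the discriminant factors into local discriminants and a nonvanishing function, and the ring of analytic germs has no zero divisors. It follows that
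$$
\lambda_*(X)=\inf\{\lambda:(X,\lambda)\in\mathcal Z\}
$$
is continuous as a function to $[0,\infty]$.

Where it is finite, $\lambda_*$ is locally a continuous selection from finitely many Lipschitz functions, so it is locally Lipschitz. Along a compact smooth path, (2.1) gives $|\dot\lambda_*|\le C(1+\lambda_*)$ almost everywhere. Since $\mathcal T$ is connected, $\lambda_*$ is finite everywhere. ∎

### 3.3 Reduction to a polynomial identity

*Proof of Theorem 2.3.* Suppose that $\lambda_*$ is as in Lemma 3.4. We derive a contradiction.

*Step 1: choice of the limit surfaces.* By conformal covariance, an $L^2$ harmonic spinor on a surface with antiperiodic cusps extends to a harmonic spinor on its compactification. Explicitly, in the coordinate $\zeta=e(x+iy)$, the decaying holomorphic modes are $\zeta^{m-1/2}(d\zeta)^{1/2}$ with $m\ge\frac12$.

So for each spin structure, $h(Y)\le1$ for some $Y\in\mathcal P_2$. The family $A(0,Z)$ is analytic, so this holds for almost every $Y$. On $\mathcal P_1$ we always have $h\le1$. Moreover, $h=0$ there for at least one of $\sigma,\sigma'$, because a torus has only one odd spin structure.

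By Proposition 3.2, we can choose first $Y_1$ and then $Y_2$ such that:

- the positive spectrum of $\mathcal D_{Y_1}$ avoids $E_2$;
- the positive spectrum of $\mathcal D_{Y_2}$ avoids $E_1\cup\operatorname{spec}\mathcal D_{Y_1}$;
- $h(Y_2)\le1$ for both spin structures.

By Proposition 3.1, $\lambda_*(X(\ell,Y_1,Y_2))$ tends to a finite limit $\lambda_0$ along a sequence $\ell\to0$. From now on we pass to subsequences without comment.

By Lemma 2.2, each spin structure contributes at most $\lfloor(h(Y_1)+h(Y_2))/2\rfloor$ entries tending to zero. This gives at most one such entry in total. Since $\lambda_*$ is a repeated entry, $\lambda_0>0$.

By Lemma 2.2 and our choices, $\lambda_0$ is an eigenvalue on exactly one of $Y_1,Y_2$. The genera play no further role, so we relabel to make this $Y_1$. Then $\lambda_0\notin E_2\cup\operatorname{spec}\mathcal D_{Y_2}$.

Choose a closed disc $\Delta\subset\mathbb C$ centred at $\lambda_0$, and a closed ball $\mathcal U\subset\mathcal P_2$ centred at $Y_2$, such that $\Delta$ contains no other eigenvalue of $Y_1$ and no eigenvalue of any $Y\in\mathcal U$. Choose $w_0$ small enough for $\Delta$. By norm convergence of the matching operators, the eigenvalues of $X(\ell,Y_1,Y)$ in $\Delta$ tend to $\lambda_0$ uniformly in $Y\in\mathcal U$. Since $\lambda_*$ is continuous and $\mathcal U$ is connected,
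$$
\lambda_*(X(\ell,Y_1,Y))\to\lambda_0\qquad\text{for every }Y\in\mathcal U. \tag{3.1}
$$

*Step 2: an exact finite-dimensional equation.* Write $K=K_1\sqcup K_2$. Let $\Omega_\ell$ be the union of $K_1$ and the two necks. It does not depend on $Y$. Along $\partial\Omega_\ell=\partial K_2$, we denote by $a,b$ the boundary data in the convention of $K_2$.

Let $H_\ell$ be $\mathcal D$ on $\Omega_\ell$, with the self-adjoint boundary condition $a=0$. Its eigenvalues in $\Delta$ tend to $\lambda_0$, and by Lemma 2.2 we may assume that their number $2N$ is constant. Denote them by $\lambda_1,\dots,\lambda_{2N}$. Choose orthonormal eigenspinors $\varphi_j$, each belonging to one spin structure, with $\varphi_{2j}=J\varphi_{2j-1}$. This gives $\mathbb C^{2N}$ a quaternionic structure and a splitting into two blocks, which we may take independent of $\ell$. Define
$$
\Lambda_\ell=\operatorname{diag}(\lambda_j),\qquad T_\ell\colon\mathbb C^{2N}\to\mathcal H,\quad T_\ell v=\sum_jv_j\,b(\varphi_j).
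$$
By (2.3), $T_\ell\to0$.

Let $\Pi$ be the projection onto the span of the $\varphi_j$. For $\lambda\in\Delta$ and $f\in\mathcal H$, there is a unique spinor $\psi^\perp$ on $\Omega_\ell$ with
$$
a(\psi^\perp)=f,\qquad\Pi\psi^\perp=0,\qquad(1-\Pi)(\mathcal D-\lambda)\psi^\perp=0.
$$
It is holomorphic in $\lambda\in\Delta$, because $H_\ell-\lambda$ is invertible on $\ker\Pi$. Put $Q_\ell(\lambda)f=b(\psi^\perp)$.

Any solution of $\mathcal D\psi=\lambda\psi$ on $\Omega_\ell$ has the form $\psi^\perp+\sum v_j\varphi_j$. By Green's formula,
$$
(\Lambda_\ell-\lambda)v=T_\ell^*a(\psi),\qquad b(\psi)=Q_\ell(\lambda)a(\psi)+T_\ell v. \tag{3.2}
$$
For real $\lambda$ outside the spectrum of $H_\ell$, the map $a(\psi)\mapsto b(\psi)$ is symmetric and commutes with $J$. By (3.2) and continuity, the same is true of $Q_\ell(\lambda)$ for all real $\lambda\in\Delta$.

For $\lambda\in\partial\Delta$, the operators $A(\lambda,Z)$ on $K_1$ have uniformly bounded inverses. By (2.3), the map $a(\psi)\mapsto b(\psi)$ therefore tends to the cusp operator $Z$, uniformly on $\partial\Delta$. Since $T_\ell\to0$, so does $Q_\ell(\lambda)$. By the maximum principle, $Q_\ell\to Z$ uniformly on $\Delta$.

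Now fix $Y\in\mathcal U$ and take $\lambda=\lambda_*(X(\ell,Y_1,Y))$. For small $\ell$, the operator $A(\lambda,Q_\ell(\lambda))$ on $K_2$ is invertible. Let $G_\ell(Y)$ be the corresponding response operator. By (3.1), $G_\ell(Y)\to G(\lambda_0,Y)$.

For a $\lambda$-eigenspinor $\psi$ on the closed surface, (3.2) gives $a(\psi)=G_\ell(Y)T_\ell v$. In particular $v=0$ implies $\psi=0$. It follows that
$$
\lambda\ \text{ is an eigenvalue of }\ \Lambda_\ell-T_\ell^*G_\ell(Y)T_\ell\ \text{ of multiplicity at least four.} \tag{3.3}
$$

*Step 3: only finitely many modes contribute in the limit.* By Lemma 2.2, the $\varphi_j$ converge to linearly independent eigenspinors on $Y_1$. By unique continuation, their sequences of $a$-coefficients at the first cusp are linearly independent. So there is an $M\in\mathbb N+\frac12$ such that this already holds for the modes $|m|\le M$.

Let $L_1,L_2$ be the $y$-lengths of the two necks, so $L_2/L_1\to\infty$. Lemma 2.1 and Cauchy's estimates give $\tilde\beta_m(\lambda_j)-\tilde\beta_m(\lambda_0)\to0$. By (2.3), the part of $T_\ell v$ in the modes $|m|\le M$ on the first circle has norm at least $ce^{-2\pi ML_1}|v|$. The remaining part has $\mathcal H$-norm at most
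$$
C\big(e^{-2\pi(M+1)L_1}+e^{-\pi L_2}\big)|v|.
$$
Hence $R_\ell=(T_\ell^*T_\ell)^{1/2}$ is invertible. We may assume that the isometries $U_\ell=T_\ell R_\ell^{-1}$ converge, as maps into $\mathcal H$, to an isometry $U$ with range in the modes $|m|\le M$ on the first circle. All these maps commute with $J$ and preserve the two blocks.

*Step 4: the polynomial.* Let $\mathcal B$ be the real vector space of Hermitian block-diagonal matrices on $\mathbb C^{2N}$ that commute with $J$. For $B\in\mathcal B$, let
$$
\operatorname{disc}B=\det\big(\tfrac12\operatorname{tr}B^{i+j}\big)_{0\le i,j<N}.
$$
This is the discriminant of the eigenvalues of $B$, with each Kramers pair counted once. Define
$$
p_\ell(B)=\operatorname{disc}(\Lambda_\ell-R_\ell BR_\ell).
$$
The map $B\mapsto\Lambda_\ell-R_\ell BR_\ell$ is a bijection of $\mathcal B$. So $p_\ell$ is a nonzero polynomial of degree at most $N(N-1)$. It does not depend on $Y$. After rescaling, we may assume that $p_\ell$ converges to a nonzero polynomial $p$.

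By (3.3), $p_\ell(U_\ell^*G_\ell(Y)U_\ell)=0$. In the limit,
$$
p\big(U^*G(\lambda_0,Y)U\big)=0\qquad\text{for all }Y\in\mathcal U.
$$
Compression by $U$ maps the block-diagonal matrices satisfying (2.6) onto $\mathcal B$. So this is a nontrivial polynomial relation between the functions $G^\varsigma_{mn}(\lambda_0,\cdot)$ with $m+n>0$. Since $\lambda_0\notin E_2$, it contradicts Proposition 3.3. ∎

### 3.4 Bounds on eigenvalue branches

On a collar of core length $\ell$, consider a mode $m\ne0$ of an eigenspinor with real eigenvalue. Put $\mu=2\pi|m|/\rho$, $p=a+b$ and $q=a-b$. With primes denoting $r$-derivatives, (2.2) becomes
$$
p'=-(\lambda+\mu)q,\qquad q'=(\lambda-\mu)p. \tag{3.4}
$$
We treat real and imaginary parts separately, so we may take $p,q$ real. The mass density of the mode is $\mathcal N=(p^2+q^2)/2$, and
$$
(pq)'=(\lambda-\mu)p^2-(\lambda+\mu)q^2=\lambda(p^2-q^2)-2\mu\mathcal N. \tag{3.5}
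$$

*Proof of Proposition 3.1.* Put $t=-\log\ell$ and $F=\lambda+2$. On the $j$th neck, write the metric as
$$
\frac{dw^2}{w^2+\ell_j^2}+(w^2+\ell_j^2)\,dx^2.
$$
Its $t$-derivative at fixed $w$ is $2j\operatorname{sech}^2r\,(dr^2-\rho^2dx^2)$. Outside the regions $|w|\le w_0/2$, the $t$-derivative of the metric is $O(\ell)$.

At a point of differentiability of $\lambda$, take $\psi$ as in (2.1). Let $\mathfrak m_j$ be the integral of $\operatorname{sech}^2r\,|\psi|^2$ over the $j$th neck. Let $\phi(w)$ be a cutoff function supported in the neck and equal to one for $|w|\le w_0/2$. In the orthonormal frame of the neck, (2.1) gives
$$
\dot\lambda=\sum_{j=1}^2j\int_{\text{neck }j}\phi\operatorname{sech}^2r\,(\Theta_{xx}-\Theta_{rr})+O(\ell F).
$$
After integration over $x$, a mode contributes $2\mu ab$ to $\Theta_{xx}$ and $\lambda\mathcal N$ to $\operatorname{tr}\Theta$. By (3.5), its contribution to $\Theta_{xx}-\Theta_{rr}$ is
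$$
\mu(p^2-q^2)-\lambda\mathcal N=\lambda\mathcal N-(pq)'-2(\lambda+\mu)q^2\le\lambda\mathcal N-(pq)'.
$$
Integrating by parts and using $|pq|\le\mathcal N$, we obtain
$$
\frac{d}{dt}\log F\le\mathfrak m_1+2\mathfrak m_2+Ce^{-t}. \tag{3.6}
$$

We claim that, for small $\ell$,
$$
\mathfrak m_j\le C\ell_jF,\qquad\mathfrak m_1+\mathfrak m_2\le1-\frac c{\log F}. \tag{3.7}
$$
Integrating (3.5) against $\phi$ gives $\int\phi\mu\mathcal N\le CF\int\mathcal N$. Since $|m|\ge\frac12$, we have $\operatorname{sech}r\le\ell_j\mu/\pi$. This proves the first inequality, which implies the second if $\lambda\le2$.

For $\lambda\ge2$, let $\mathfrak n$ be the mass of $\psi$ in the two regions $|r|\le1$. Lemma A.1, summed over the modes, gives $\mathfrak n\le C(1-\mathfrak n)\log\lambda$. Since $\mathfrak m_1+\mathfrak m_2\le\mathfrak n+(1-\mathfrak n)\operatorname{sech}^21$, the second inequality follows.

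By (3.6), $\log F\le Ct$ for $t\ge1$. Then (3.6) and (3.7) give
$$
\frac d{dt}\log(\ell^2F)\le-\frac ct+Ce^{-t}.
$$
So $\ell^2F\to0$, and $\mathfrak m_2\to0$. The right-hand side of (3.6) is then eventually at most $3/2$, which gives $\mathfrak m_2=O(e^{-t/2})$. Consequently,
$$
\frac d{dt}\log(\ell F)\le-\frac ct+Ce^{-t/2}.
$$
So $\ell F\to0$, and $\mathfrak m_1\to0$. The right-hand side of (3.6) is now eventually at most $1/2$, which gives $\mathfrak m_1=O(e^{-t/2})$. Thus the right-hand side of (3.6) is integrable, and $F$ is bounded. ∎

### 3.5 Absence of constant eigenvalues

**Lemma 3.5.** *Let $\psi$ be an $L^2$ eigenspinor with nonzero eigenvalue on a connected finite-area hyperbolic spin surface. If, in some cusp, all its negative modes vanish, or all its positive modes vanish, then $\psi=0$.*

*Proof.* Applying $J$ if necessary, we assume that the negative modes vanish. A zero mode has constant length, so it vanishes in every cusp. Hence $\psi$ and its derivatives are bounded.

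Write the surface as a quotient of the upper half-plane, with the given cusp at $\infty$, of width one. The components $\psi^\pm$ lift to functions $f_\pm$ on $\Gamma\backslash\mathrm{SL}_2(\mathbb R)$, one of weight $1$ and one of weight $-1$. Along the horocycles $y=\text{const}$, right differentiation by $E=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ is $y\partial_x$. So the mean of $-i(Ef_\pm)\overline{f_\pm}$ over such a horocycle is
$$
\sum_{m>0}2\pi my\,|\psi^\pm_m(y)|^2\ge0.
$$
As $y\to0$, these closed horocycles equidistribute in the unit tangent bundle [Sa]. Hence $\langle-iEf_\pm,f_\pm\rangle\ge0$.

The symmetric part of $E$ changes weights by $\pm2$, so it does not contribute to this inner product. The antisymmetric part contributes $\frac12\|f\|^2$ for one of the two components $f$, and $-\frac12\|f\|^2$ for the other. So one component vanishes. Since the eigenvalue is nonzero, both vanish. ∎

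*Proof of Proposition 3.2.* The operators $A(\lambda,Z)$ form an analytic Fredholm family of index zero on $\mathcal P_i$. So it suffices to fix one spin structure, assume that $\lambda>0$ is an eigenvalue for every $Y$, and derive a contradiction.

*Step 1: paired pants.* Cut $\Sigma_i$ along separating curves into a chain of two-holed tori. These curves are antiperiodic. Cut each torus along a nonseparating curve. Divide the resulting four-holed sphere into two pairs of pants $P,P^*$, each containing one copy of that curve. We set $P^{**}=P$, and call the curve that divides the four-holed sphere *distinguished*.

The pants $P$ and $P^*$ have the same boundary types. After all curves are pinched, they are therefore isomorphic hyperbolic spin surfaces, by an isomorphism matching their distinguished cusps.

Give all the cutting curves length $\ell$. Give the distinguished curves twist $\theta$, and the others twist zero. Let $\ell\to0$ along a sequence for which $\beta_0=e^{i\lambda d}$ has a constant value $\zeta$. Since $\lambda\neq0$, any $\zeta$ of modulus one is possible. For real $\theta$, the matching operators converge to an operator $A_0$. Its boundary conditions are $b_m=Z_ma_m$ for $m\ne0$, and $b_0=\zeta Va_0$ for the vectors of zero modes, where $V$ is a fixed unitary matrix.

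For solutions satisfying just the conditions with $m\ne0$, Green's formula gives $|a_0|=|b_0|$. So $b_0=V'a_0$ for a unitary matrix $V'$ independent of $\zeta$. Choose $\zeta$ such that $V'-\zeta V$ is invertible. Then elements of $\ker A_0$ have no zero modes, and
$$
\ker A_0=\bigoplus_P\mathcal E_P,
$$
where $\mathcal E_P$ is the $L^2$-eigenspace of the thrice-punctured sphere $P$.

*Step 2: complex twists.* For fixed $\ell$, the operator defined by (2.3) is compact and holomorphic in $\theta$ for $|\operatorname{Im}\theta|<L$. By assumption, the matching operator is noninvertible for all real $\theta$. By the analytic Fredholm theorem, it is noninvertible on the whole strip.

Take $\theta=iL+\frac i\pi\log\varepsilon$, with $0<\varepsilon<1$. Then $e(-m\theta)\beta_m$ equals $\varepsilon^{2m}\tilde\beta_m$ for $m>0$, and tends to zero uniformly for $m<0$. Pass to a subsequence along which every $\tilde\beta_m$ converges. The matching operators then converge in norm. Their limit is noninvertible and has index zero.

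Write $a^P_m$ for the data at the distinguished boundary circle of $P$. We have shown that for every $\varepsilon$ there is a spinor $\psi\ne0$ with $A_0\psi=(0,f)$, where the only nonzero components of $f$ are
$$
f^P_m=c^P_m\,\varepsilon^{2m}a^{P^*}_{-m}(\psi),\qquad m>0. \tag{3.8}
$$
The numbers $c^P_m$ are independent of $\varepsilon$, and $C^{-1}\le|c^P_m|\le C$.

*Step 3: the limit $\varepsilon\to0$.* Let $I_P$ be the set of $m>0$ that occur as the first nonzero positive mode of an element of $\mathcal E_P$. By Lemma 3.5, $|I_P|=\dim\mathcal E_P$. Because of $J$, the negative modes give the same set. Also, $I_P=I_{P^*}$. Using bases in echelon form, we see that both subspaces
$$
\big\{(\varepsilon^ma^P_{m}(\varphi))_{m>0}:\varphi\in\mathcal E_P\big\},\qquad
\big\{(\varepsilon^ma^P_{-m}(\varphi))_{m>0}:\varphi\in\mathcal E_P\big\} \tag{3.9}
$$
converge to the coordinate subspace $\mathbb C^{I_P}$ as $\varepsilon\to0$.

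Put $\xi^P_m=\varepsilon^ma^P_{-m}(\psi)$ for $m>0$. If $\xi=0$, then $\psi\in\ker A_0$, and $\psi=0$ by Lemma 3.5. So we may normalise $\|\xi\|=1$. Then $\|f\|=O(\varepsilon^{1/2})$, and $\psi$ is within $O(\varepsilon^{1/2})$ of $\ker A_0$. Hence $\xi^P$ is within $O(\varepsilon)$ of the second subspace in (3.9). A subsequence of the vectors $\xi$ therefore converges to a unit vector $\xi^0\in\bigoplus_P\mathbb C^{I_P}$.

For $\varphi\in\mathcal E_P$, Green's formula and (3.8) give
$$
\sum_{m>0}c^P_m\,\xi^{P^*}_m\,\overline{\varepsilon^ma^P_m(\varphi)}=0.
$$
In the limit, the vector $(c^P_m\xi^{0,P^*}_m)_m$ is orthogonal to $\mathbb C^{I_P}$. It is also supported in $I_{P^*}=I_P$, so it is zero. This holds for every $P$, contradicting $\xi^0\ne0$. ∎

**Remark 3.6.** The proof uses a decomposition of each $\Sigma_i$ into pairs of isomorphic spin pants. A surface of genus two consists of only two pairs of pants, so it cannot be divided into two pieces of this kind. We do not know whether Theorem 2.3 holds for $g=2$.

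### 3.6 Algebraic independence

We first express the response operator as a Dirichlet series. Uniformise $Y\in\mathcal P_i$ with the first cusp at $\infty$, of width one, and coordinate $z=x+iy$. Let $\tilde\Gamma$ be the full preimage of its Fuchsian group in $\mathrm{SL}_2(\mathbb R)$. A spin structure $\varsigma$ corresponds to a character $\chi_\varsigma\colon\tilde\Gamma\to\{\pm1\}$ with $\chi_\varsigma(-1)=-1$.

Put $s=\frac12-i\lambda$. For $\operatorname{Re}s>1$, define
$$
S^\varsigma_{mn}(s,Y)=\sum_\delta\chi_\varsigma(\delta)\,c^{-2s}\,e\Big(\frac{na+md}c\Big)\,\Phi_s\Big(\frac{mn}{c^2}\Big),\qquad
\Phi_s(\xi)=\sum_{k\ge0}\frac{(-4\pi^2\xi)^k}{k!\,(2s)_k}. \tag{3.10}
$$
The sum is over the double cosets, modulo integer translations, of elements $\delta=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\tilde\Gamma$ with $c>0$. It converges absolutely. Indeed, $c\ge1$ by Shimizu's lemma, and $\sum c^{-2\operatorname{Re}s}$ converges as in the constant term of an Eisenstein series.

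Call two families of functions of $Y$ *equivalent* if corresponding members are related by invertible affine maps independent of $Y$.

**Lemma 3.7.** *There are functions $\mathcal K^\varsigma_{mn}(\lambda,Y)$, independent of $w_0$ and meromorphic in $\lambda\in\mathbb C$, with the following property. Outside a discrete set of $\lambda$ independent of $Y$, they are equivalent to $G^\varsigma_{mn}$ wherever the latter are defined, and to $S^\varsigma_{mn}$ when $s>1$ is real.*

*Proof.* Let $W_m$ be the decaying solution of (2.2) with $\rho=1/y$, normalised by $e^{\nu y}a\to1$. By the proof of Lemma 2.1, it is entire in $\lambda$. Choose a second solution $V_m$, meromorphic in $\lambda$, with Wronskian one.

For $\lambda$ outside the spectrum, applying the resolvent gives a unique solution $\Psi_n$ of the eigenvalue equation on $Y$ that differs by an $L^2$ spinor from the mode $V_n$, cut off to the first cusp. Its $m$th mode there is $\delta_{mn}V_n+\mathcal K_{mn}W_m$. This defines $\mathcal K_{mn}$. Replacing $V_n$ by any other solution independent of $W_n$ gives an equivalent family. Evaluating at the boundary of the neck shows that $G_{mn}$ is equivalent to $\mathcal K_{mn}$.

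For $\operatorname{Re}s>1$, the Frobenius method gives an eigenspinor on the half-plane of the form $y^se(nx)(\mathbf e+O(y))$, where $\mathbf e=(1,-i)$. It is independent of $W_n$, since the self-adjoint mode operator on the full cylinder has no nonreal eigenvalue. Its Poincaré series converges, and the sum of the nonidentity terms is $O(y^{1-\operatorname{Re}s})$ in each cusp. So this series can be used for $\Psi_n$.

Let $E^*$ be the transform of $y^s\mathbf e$ under $z\mapsto-1/z$. Its leading coefficient at $y=0$ is $|x|^{-2s}\operatorname{sgn}(x)\mathbf e$. With $t=x+d/c$, the term of the Poincaré series belonging to $\delta$ has leading coefficient
$$
\chi(\delta)\,c^{-2s}e(na/c)\,e\big(-n/(c^2t)\big)\,|t|^{-2s}\operatorname{sgn}(t)\,\mathbf e.
$$
An eigenspinor of the form $y^s$ times an analytic function is determined by its leading coefficient. Expanding the exponential therefore shows that this term equals
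$$
\chi(\delta)\,c^{-2s}e(na/c)\sum_{k\ge0}\frac{(2\pi in/c^2)^k}{k!\,(2s)_k}\,\partial_x^kE^*(z+d/c).
$$
The series converges by Cauchy's estimates.

By unfolding, the nonidentity terms contribute $S_{mn}\int_{\mathbb R}E^*(x+iy)e(-mx)\,dx$ to the $m$th mode. This integral is a multiple of $W_m$, independent of $Y$. It is nonzero for real $s>1$. Indeed, after multiplication by $y^{s-1}$, it tends to $\int E^*(x+i)\,dx$ as $y\to0$. The first component of this vector has imaginary part $\pm\int|x+i|^{-2s-1}dx\ne0$. ∎

We now vary $Y$ by twisting along $\eta=\eta_i$. Let $\ell_\eta$ be its length. Consider the lifts of $\eta$ that bound the complementary region containing the cusp at $\infty$. They are semicircles bounding disjoint half-discs. Modulo integer translations, they form two nonempty sets $\mathcal L_+$ and $\mathcal L_-$, according to which side of $\eta$ faces $\infty$. Write $x_p$ and $r_p$ for the centre and radius of such a lift $p$. Then $\sum_p2r_p\le1$.

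Choose a pair of pants bounded by the first cusp, the $+$ side of $\eta$, and another closed geodesic, of length $\ell'$. Hyperbolic trigonometry shows that the corresponding lift $p_+\in\mathcal L_+$ has radius
$$
r_+=\frac{\sinh(\ell_\eta/2)}{2\big(\cosh(\ell_\eta/2)+\cosh(\ell'/2)\big)}.
$$
As $\ell_\eta\to\infty$ with $\ell'$ fixed, $r_+\to\frac12$, so the sum of all other radii tends to zero. Given $M\ge1$, we can therefore fix $Y$ such that every other radius is less than $r_+/(2M)$. Let $p_-\in\mathcal L_-$ have maximal radius $r_-$.

Let $Y^\tau$ be obtained by twisting $Y$ a distance $\tau$ along $\eta$, keeping the region containing $\infty$ fixed. Let $k(\delta)$ be the number of lifts of $\eta$ crossed by the geodesic from $\infty$ to $\delta\infty$. Then
$$
c_\delta(\tau)=e^{-k(\delta)\tau/2}P_\delta(e^\tau), \tag{3.11}
$$
where $P_\delta$ is a polynomial of degree exactly $k(\delta)$ with nonzero constant term.

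To see this, note that twisting multiplies $\delta$ by translations along the crossed lifts. Each translation is $e^{\tau/2}\pi^++e^{-\tau/2}\pi^-$, with projections $\pi^\pm$ of rank one. The two extreme coefficients of $P_\delta$ are nonzero because distinct lifts have distinct endpoints, none of which is a parabolic fixed point.

Suppose that $k(\delta)=1$. The crossed lift is seen as a semicircle $p$ from one end of the geodesic, and as a semicircle $p'$ from the other. The signed distance between the feet of the perpendiculars from the two ends has the form $\tau-t_\delta$. Put $u=\tanh((\tau-t_\delta)/2)$. With a suitable sign convention for the twist, the identity $(\delta z-a/c)(z+d/c)=-c^{-2}$ gives
$$
\frac ac=x_p+r_pu,\qquad-\frac dc=x_{p'}+r_{p'}u,\qquad c^{-2}=r_pr_{p'}(1-u^2). \tag{3.12}
$$
The root of $P_\delta$ is $-e^{t_\delta}$.

For given $(p,p')\in\mathcal L_+\times\mathcal L_-$, the numbers $t_\delta$ run once through a coset of $\ell_\eta\mathbb Z$. This coset is the difference of the positions on $\eta$ of the two feet. Distinct elements of $\mathcal L_-$ have distinct feet, so $p$ and the coset determine $p'$. The remaining double cosets with $k=1$ are the elements $-\delta^{-1}$, which have the same $c$ and opposite $\chi_\varsigma$.

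For real $s_0>1$, define vectors $B_t(\tau)$, indexed by $\varsigma\in\{\sigma,\sigma'\}$ and $|m|,|n|\le M$ with $m+n>0$, by
$$
B_t(\tau)^\varsigma_{mn}=\sum_{k(\delta)=1,\ t_\delta=t}\chi_\varsigma(\delta)\,c^{-2s_0}\,e\Big(\frac{na+md}c\Big).
$$
Denote the finite-dimensional coordinate space containing them by $\mathcal V$.

**Lemma 3.8.** *If $s_0$ is large enough, then for every $\tau$ the vectors $B_t(\tau)$, $t\in\mathbb R$, span $\mathcal V$.*

*Proof.* Let $t_0+\ell_\eta\mathbb Z$ be the coset belonging to $(p_+,p_-)$, and let $\mathcal C$ be the set of all pairs with this coset. By (3.12),
$$
B_{t_0+j\ell_\eta}(\tau)^\varsigma_{mn}=\epsilon_\varsigma^{\,j}\,(1-u_j^2)^{s_0}f^\varsigma_{mn}(u_j),\qquad u_j=\tanh\frac{\tau-t_0-j\ell_\eta}2.
$$
Here $\epsilon_\varsigma$ is the value of $\chi_\varsigma$ on the lift of $\eta$ with positive trace, and
$$
f^\varsigma_{mn}(u)=\sum_{(p,p')\in\mathcal C}\pm(r_pr_{p'})^{s_0}\big[e(n\alpha-m\alpha')-e(n\alpha'-m\alpha)\big],
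$$
with $\alpha=x_p+r_pu$ and $\alpha'=x_{p'}+r_{p'}u$. The signs depend only on $\varsigma,p,p'$. The functions $f^\varsigma_{mn}$ are entire and independent of $\tau$.

Suppose that a linear functional $(l^\varsigma_{mn})$ annihilates all these vectors. Put $f^\varsigma=\sum_{m,n}l^\varsigma_{mn}f^\varsigma_{mn}$. Since the spin structures differ on $\eta$, we have $\epsilon_\sigma=-\epsilon_{\sigma'}$. The points $u_j$ accumulate at $\pm1$. Taking even and odd $j$ separately gives $f^\sigma+f^{\sigma'}\equiv0$ and $f^\sigma-f^{\sigma'}\equiv0$. So it suffices to show that the $f^\varsigma_{mn}$ are linearly independent for each $\varsigma$.

Every pair in $\mathcal C$ other than $(p_+,p_-)$ has $p\ne p_+$, and hence a strictly smaller product of radii. So as $s_0\to\infty$, the function $(r_+r_-)^{-s_0}f^\varsigma_{mn}$ converges locally uniformly to the single signed bracket belonging to $(p_+,p_-)$. This is a combination of two exponentials in $u$, with frequencies $nr_+-mr_-$ and $nr_--mr_+$.

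The map $(m,n)\mapsto nr_+-mr_-$ is injective for $|m|,|n|\le M$, because $0<r_-<r_+/(2M)$. The two frequencies are its values at $(m,n)$ and $(-n,-m)$. So all frequencies arising from pairs with $m+n>0$ are distinct. The limit functions are therefore linearly independent, and so are the $f^\varsigma_{mn}$ for large $s_0$. ∎

*Proof of Proposition 3.3.* Fix $M$ and a degree bound. Let $\pi_1,\dots,\pi_k$ be all monomials on $\mathcal V$ within that bound. Their span is invariant under invertible affine changes of the coordinates.

We claim that there are $\tau_1,\dots,\tau_k$ such that
$$
\mathcal F(s)=\det\big(\pi_l(S(s,Y^{\tau_j}))\big)_{l,j}\not\equiv0. \tag{3.13}
$$

The proposition follows from this claim. By Lemma 3.7, the same determinant formed with $\mathcal K(\lambda,Y^{\tau_j})$ is then a nonzero meromorphic function of $\lambda$. So, outside a countable set of $\lambda>0$, no nonzero polynomial within the degree bound vanishes at all the points $G(\lambda,Y^{\tau_j})$. By Proposition 3.2 and analytic Fredholm theory, the entries of $G(\lambda,\cdot)$ are locally quotients of analytic functions on all of $\mathcal P_i$. A polynomial relation on one open set would therefore hold wherever the entries are defined, including at the $Y^{\tau_j}$. We take $E_i$ to be the union of the exceptional sets over all $M$ and all degree bounds.

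To prove the claim, consider finite products of the functions $c_\delta(\tau_j)$, regarded as analytic functions of $(\tau_1,\dots,\tau_k)$. There are countably many. Choose a point at which two such products have the same value only if they are the same function. Suppose that $\mathcal F\equiv0$ for this point.

Expanding the determinant using (3.10) gives an absolutely convergent series
$$
0=\sum_\omega A_\omega(s)\,C_\omega^{-2s},
$$
where each $C_\omega$ is one of these products. Take $s_0$ as in Lemma 3.8. As $s\to s_0+i\infty$, the factors $\Phi_s(mn/c^2)$ tend to one uniformly in $\delta$. So $A_\omega(s)$ converges, uniformly in $\omega$, to the coefficient $A_\omega$ obtained by omitting them.

The almost periodic function $t\mapsto\sum_\omega A_\omega C_\omega^{-2s_0-2it}$ therefore tends to zero at $+\infty$. All its Fourier coefficients vanish, so
$$
\sum_{C_\omega=C}A_\omega=0\qquad\text{for every }C. \tag{3.14}
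$$

Choose a finite set $\mathcal R\subset\mathbb R$ such that the vectors $B_t(\tau_j)$, $t\in\mathcal R$, span $\mathcal V$ for every $j$. For $\mathbf z=(z_t)_{t\in\mathcal R}$ in the unit polydisc, define a weight $\mathbf z^\delta$ as follows. If all roots of $P_\delta$ have the form $-e^t$ with $t\in\mathcal R$, it is the product of the corresponding $z_t$, with multiplicities. Otherwise it is zero. Define holomorphic maps $\mathcal S_j$ from the polydisc to $\mathcal V$ by
$$
\mathcal S_j(\mathbf z)^\varsigma_{mn}=\sum_\delta\mathbf z^\delta\,\chi_\varsigma(\delta)\,c^{-2s_0}\,e\Big(\frac{na+md}c\Big)\bigg|_{\tau=\tau_j}.
$$

By (3.11) and the choice of the $\tau_j$, the number $C_\omega$ determines, for each $j$, the multiset of roots of the factors involving $\tau_j$. So it determines the product of the weights of all its factors. Multiplying (3.14) by this product and by $C^{-2s_0}$, and summing, gives
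$$
\det\big(\pi_l(\mathcal S_j(\mathbf z_j))\big)_{l,j}=0
$$
for all independent choices of $\mathbf z_1,\dots,\mathbf z_k$.

However, $\partial\mathcal S_j/\partial z_t(0)=B_t(\tau_j)$. So each $\mathcal S_j$ is a submersion at zero, and its image contains an open subset of $\mathcal V$. Since the monomials are linearly independent, $\det(\pi_l(v_j))$ is a nonzero polynomial on $\mathcal V^k$. It cannot vanish on a product of nonempty open sets. This contradiction proves (3.13). ∎

Propositions 3.1–3.3 have now been established, which completes the proof of Theorem 2.3.

## A Non-concentration at the core geodesic

**Lemma A.1.** *There is an absolute constant $C$ with the following property. Let $\lambda\ge2$ and $\alpha>0$, and let $(p,q)$ be a real solution of (3.4) with $\mu=\lambda\alpha/\cosh r$. Then*
$$
\int_{|r|\le1}\mathcal N\,dr\le C\,B\log\lambda,\qquad\text{where}\quad B=\int_{1\le|r|\le2}\mathcal N\,dr.
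$$

*Proof.* We abbreviate $\cosh r$ and $\sinh r$ to $\mathrm{ch}$ and $\mathrm{sh}$. There is an $\varepsilon_1\in[1,2]$ with $\mathcal N(\varepsilon_1)+\mathcal N(-\varepsilon_1)\le B$.

If $\alpha\ge2\cosh2$, then (3.5) gives $(pq)'\le-2\lambda\mathcal N$ on $[-2,2]$. Integration over $[-\varepsilon_1,\varepsilon_1]$ proves the claim. So we assume that $\alpha\le2\cosh2$.

Put
$$
W=\frac\lambda2\big[(\mathrm{ch}-\alpha)p^2+(\mathrm{ch}+\alpha)q^2\big],\qquad\delta=\max(|1-\alpha|,1/\lambda).
$$
Direct computation from (3.4) gives
$$
W'=\lambda\,\mathrm{sh}\,\mathcal N,\qquad W=\lambda(\mathrm{ch}+\alpha)q^2+\tfrac12\mathrm{ch}\,(pq)', \tag{A.1}
$$
$$
\lambda(\mathrm{ch}^2-\alpha^2)\mathcal N=\mathrm{ch}\,W+\tfrac12\alpha\,\mathrm{ch}\,(pq)'. \tag{A.2}
$$

*The inner region.* Suppose that $\lambda^{-1/2}\le\varepsilon\le2$, and that at $r=\pm\varepsilon$,
$$
|W|\lesssim\lambda\varepsilon B,\qquad|pq|\lesssim B,\qquad\mathcal N\lesssim B/\varepsilon. \tag{A.3}
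$$
We claim that
$$
\int_{-\varepsilon}^\varepsilon\mathcal N\lesssim\varepsilon^2B/\delta. \tag{A.4}
$$
By (A.1),
$$
\big(rW-\tfrac12\mathrm{ch}\,pq\big)'=\lambda(\mathrm{ch}+\alpha)q^2+\lambda r\,\mathrm{sh}\,\mathcal N-\tfrac12\mathrm{sh}\,pq\ \gtrsim\ \lambda(q^2+r^2\mathcal N).
$$
With all integrals over $[-\varepsilon,\varepsilon]$, this gives $\int(q^2+r^2\mathcal N)\lesssim\varepsilon^2B$. Integrating (3.5) then gives $|1-\alpha|\int p^2\lesssim\varepsilon^2B$. Also,
$$
\int p^2=[rp^2]_{-\varepsilon}^{\varepsilon}-2\int rpp'\lesssim B+\lambda\int|rpq|\lesssim\lambda\varepsilon^2B.
$$
These three estimates prove (A.4).

Fix a sufficiently large absolute constant $\kappa$. If $\kappa\delta\ge1$, then (A.4) with $\varepsilon=\varepsilon_1$ proves the lemma. Otherwise, put $\varepsilon=\sqrt{\kappa\delta}<1$.

*The outer region.* On $[\varepsilon,2]$, the function $k=\sqrt{\mathrm{ch}^2-\alpha^2}$ is comparable to $r$, and
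$$
W\ge\lambda k|pq|,\qquad\lambda r^2\mathcal N\lesssim W\lesssim\lambda\mathcal N.
$$
Put $I=W/k$ and $f=\alpha\,\mathrm{sh}\,\mathrm{ch}/(2k^3)$. By (A.1) and (A.2), $I'=f\,(pq)'$. Since $|f|\lesssim r^{-2}$ and $|f'|\lesssim r^{-3}$, the function $\tilde I=I-fpq$ satisfies
$$
|\tilde I-I|\lesssim\frac I{\lambda r^2},\qquad|\tilde I'|\lesssim\frac I{\lambda r^3}.
$$
Because $\lambda\varepsilon^2\ge\kappa$, the functions $I$ and $\tilde I$ are comparable. Gronwall's inequality shows that their values at any two points of $[\varepsilon,2]$ are comparable. Averaging over $[1,2]$ gives $I\lesssim\lambda B$. Hence
$$
W\lesssim\lambda rB,\qquad|pq|\lesssim B,\qquad\mathcal N\lesssim B/r\qquad\text{on }[\varepsilon,2].
$$
The same holds on $[-2,-\varepsilon]$ with $|r|$ in place of $r$, by the symmetry $(p,q)(r)\mapsto(p,-q)(-r)$.

Thus $\int_{\varepsilon\le|r|\le1}\mathcal N\lesssim B\log\lambda$. Moreover (A.3) holds, so (A.4) gives $\int_{|r|\le\varepsilon}\mathcal N\lesssim B$. ∎
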